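# Reeb chords of a cotangent fibre and a question of Besse

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that every geodesic leaving a point $x$ of a Riemannian manifold comes back to $x$. Besse asked in 1978 whether there is then a time at which they are all at $x$. We show that the answer is no in every dimension $n\ge3$. The counterexamples are arbitrarily $C^\infty$-close to the round sphere, or to any other compact rank one symmetric space, and their return times can be taken uniformly bounded. We regard loops at $x$ as Reeb chords of a conormal bundle, design a Hamiltonian perturbation with the required chords, and realize it by a metric. We then show that the Bott–Samelson theorem survives the loss of a common return time: it holds for every Reeb flow on a cosphere bundle in which some fibre has bounded return times.

## 1 Introduction

This paper is about a recurrence problem: *if all geodesics from a point come back, must they come back together?* Let $(M,g)$ be a complete connected Riemannian manifold of dimension $n\ge2$, and let $x\in M$. All geodesics have unit speed. Following Besse [Bes78, Chapter 7], we call $(M,g)$

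- a *$Z^x$-manifold* if every geodesic $\gamma$ with $\gamma(0)=x$ has $\gamma(t)=x$ for some $t>0$;
- a *$Y^x_l$-manifold*, for a given $l>0$, if every geodesic $\gamma$ with $\gamma(0)=x$ has $\gamma(l)=x$.

The second condition is very restrictive. By the Bott–Samelson theorem, in the form given by Bérard-Bergery [BB77], a $Y^x_l$-manifold is closed, has finite fundamental group, and has rational cohomology ring generated by one element. The following question goes back to [Bes78].

**Question 1.1.** *Is every $Z^x$-manifold a $Y^x_l$-manifold for some $l>0$?*

There is good evidence for a positive answer. Wadsley [Wad75] proved that if all geodesics are closed then they have a common period, although for general flows this fails [Sul76]. Bauermeister [Bau25], who records Question 1.1 as open, answered it affirmatively for real analytic metrics.

Chernov, Kinlaw and Sadykov [CKS10] weakened the $Y^x_l$ condition in another direction, which leads to a second question.

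**Question 1.2.** *Suppose there are times $l_\mu\to\infty$ such that $\gamma(l_\mu)\to x$, uniformly over all geodesics with $\gamma(0)=x$. Is $(M,g)$ a $Y^x_l$-manifold for some $l>0$?*

Our main result answers both questions in the negative.

**Theorem 1.3.** *Let $(M,g_0)$ be a closed connected Riemannian manifold of dimension $n\ge3$, and let $x\in M$. Assume that the geodesic flow is $2\pi$-periodic, and that the geodesics starting at $x$ meet $x$ only at times in $2\pi\mathbb Z$. Then there are smooth metrics $g$, arbitrarily $C^\infty$-close to $g_0$ and equal to $g_0$ outside an arbitrarily small neighbourhood of $x$, with the following properties.*

1. *Every $g$-geodesic starting at $x$ is back at $x$ at one of the times $2\pi$, $4\pi$, $6\pi$.*
2. *There is no $l>0$ for which $(M,g)$ is a $Y^x_l$-manifold.*
3. *There are times $l_\mu\to\infty$ such that $\gamma(l_\mu)\to x$, uniformly over all $g$-geodesics with $\gamma(0)=x$.*

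*The same statement holds with (1) replaced by:*

*(1′) $(M,g)$ is a $Z^x$-manifold, and the first return times to $x$ are unbounded.*

After rescaling, every compact rank one symmetric space of dimension at least three satisfies the hypotheses. In particular there are counterexamples on $S^n$ for all $n\ge3$.

### 1.1 Reeb flows and topology

Theorem 1.3 shows that the topology of $Z^x$-manifolds cannot be deduced from Bérard-Bergery's theorem by finding a common return time. Our second result shows that a bound on the return times is enough, even for Reeb flows.

Let $M$ be closed, and let $\Sigma\subset T^*M$ be a *fibrewise starshaped* hypersurface, that is, the image of the unit cotangent bundle under multiplication by a smooth positive function. The Liouville form restricts to a contact form on $\Sigma$. Write $\phi^t$ for its Reeb flow and $\Lambda_x:=\Sigma\cap T_x^*M$.

**Theorem 1.4.** *Let $M$ be closed and connected, of dimension $n\ge2$. Suppose there exist $x\in M$ and $L>0$ such that every $z\in\Lambda_x$ has $\phi^t(z)\in\Lambda_x$ for some $t\in(0,L]$. Then $\pi_1(M)$ is finite, and the integral cohomology ring of the universal cover $\widetilde M$ is generated by one element.*

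**Remark 1.5.** Under the stronger hypothesis $\phi^l(\Lambda_x)=\Lambda_x$, this is due to Frauenfelder, Labrousse and Schlenk [FLS15]; see also [Dah18]. For geodesic flows with bounded return times, Bauermeister [Bau25] proved that $\pi_1(M)$ is finite. What Theorem 1.4 adds is the cohomology ring without a common return time, and the extension to Reeb flows.

**Remark 1.6.** We do not decide Question 1.1 for surfaces. Nor do we know whether Theorem 1.4 holds when the return times are unbounded.

### 1.2 The method of proof

Our arguments have parallels in Merry's treatment of Reeb chords with conormal boundary conditions [Mer14]. It has a geometric half and a homological half.

The geometric half is to insert a Hamiltonian diffeomorphism $\psi$ into the boundary condition. Chords then become *relative leaf-wise intersection points*, which are the critical points of a perturbed action functional. Merry shows that such points cannot be destroyed. In our model, a similar perturbation $\psi$ makes the chords fill out the whole Legendrian.

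Here is the model. Let $S$ be the unit sphere in $T_xM$. Identify a Poincaré section with a neighbourhood of the zero section in $T^*S$, so that the zero section consists of the geodesics through $x$. Suppose the return map is the cotangent lift of a diffeomorphism $\rho$ of $S$. Perturb the boundary condition at both ends by the fibre translation $\psi$ along $du$. The chords that go round $m$ times are then the critical points of the reduced action
$$u\circ\rho^m-u:S\to\mathbb R .$$
So we want the critical sets for $m=1,2,3$ to cover $S$, with none of these functions constant for any $m\ge1$. This is possible if $\rho$ permutes small balls in arbitrarily long cycles, and that is why we need $\dim S\ge2$.

The difficulty is that $\psi$ does not come from a change of metric. We overcome it by building a metric with *two* invariant wave fronts whose union contains the front issuing from $x$. A geodesic from $x$ stays on one of the two fronts forever. It returns to $x$ whenever that front coincides locally with the front issuing from $x$. The construction is explicit and needs no Floer theory. When the two fronts are equal, it reduces to changing the return map by regluing a geodesic sphere, a device used by Weinstein [Bes78, Appendix C].

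The homological half of [Mer14] compares the complex generated by chords with the Morse complex of a path space. A similar comparison, quoted as Theorem 4.2, is used for Theorem 1.4. We show that bounded return times allow only linearly many chords between two fibres, which limits the growth of the path space homology.

## 2 Preliminaries

Throughout Sections 2 and 3, $(M,g_0)$ and $x$ are as in Theorem 1.3. We use the following conventions.

- $S\subset T_xM$ is the unit sphere, and $c_\theta$ is the $g_0$-geodesic with $c_\theta(0)=x$ and $\dot c_\theta(0)=\theta\in S$.
- $(r,\theta)$ are geodesic polar coordinates for $g_0$ around $x$.
- *Small* means lying in a sufficiently small $C^\infty$-neighbourhood of $0$.

We will often use the fact that if $|df|\equiv1$, then the gradient lines of $f$ are unit speed geodesics, and the time elapsed along them equals the increase in $f$.

### 2.1 The shell

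Let $R_0>0$ be less than the injectivity radius at $x$. The compact set $\{c_\theta(s)\mid\theta\in S,\ R_0\le s\le2\pi-R_0\}$ does not contain $x$. Choose $R<R_0$ less than its distance from $x$. Then for $0<r<R$, the geodesic $c_\theta$ meets the sphere of radius $r$ only at the times $\pm r$ modulo $2\pi$, in the points $(r,\pm\theta)$. We may take $R$ as small as we like.

Fix numbers
$$0<r_0<a'<a<b<b'<r_1<R,$$
and set $P:=[r_0,r_1]\times S$. Fix also a closed coordinate ball $B\subset S$ with $B\cap(-B)=\emptyset$. We will change the metric only in
$$C:=[a',b']\times B .$$
The choice of $R$ and $B$ gives
$$c_\theta(s)\notin C\qquad\text{for all }\theta\in B,\ s\in[r_1,2\pi+r_0].\tag{2.1}$$
Indeed, a point of such an arc that lies in the ball of radius $R$ has $r\ge r_1$, or has $r\le r_0$, or lies over $-B$.

### 2.2 Wave fronts

**Lemma 2.1.** *For every small $u\in C^\infty(S)$ there is a unique $f_u\in C^\infty(P)$ with*
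$$|df_u|_{g_0}=1,\qquad\partial_rf_u>0,\qquad f_u(r_0,\cdot)=r_0+u .$$
*It depends continuously on $u$ in the $C^\infty$ topology, and equals $r$ when $u=0$. Its gradient lines foliate $P$ and run from the inner boundary to the outer one. The line starting at $(r_0,\theta)$ is radial if and only if $du(\theta)=0$. If in addition $u(\theta)=0$, then $f_u=r$ along this line.*

*Proof.* This is the method of characteristics. At $(r_0,\theta)$ there is a unique outward unit covector whose restriction to the sphere is $du(\theta)$. It equals $dr$ exactly when $du(\theta)=0$. For $u=0$ the geodesics with these initial conditions are the radial lines, so for small $u$ they still foliate $P$ and cross both boundary components transversely. Define $f_u$ along each of them to be $r_0+u(\theta)$ plus arc length. ∎

### 2.3 Cycles of balls

Identify $B$ with the unit ball of $\mathbb R^{n-1}$, and recall that $n-1\ge2$. Choose pairwise disjoint closed balls $B_\nu$, $\nu\ge1$, inside the ball of radius $1/2$. Write $B_\nu'$ for the ball concentric with $B_\nu$ of half its radius.

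Let $Z_\nu$ be the infinitesimal rotation about the centre of $B_\nu$ in the first two coordinates, multiplied by a radial cutoff function that is supported in $B_\nu$ and equals $1$ on $B_\nu'$. Choose odd integers $3\le k_1<k_2<\cdots$ so large that
$$Z:=\sum_\nu\frac{2\pi}{k_\nu}Z_\nu$$
converges in $C^\infty$ to a small vector field on $S$. Let $\rho_s$ be its flow, and put $\rho:=\rho_1$. On $B'_\nu$ the map $\rho$ is the rotation through $2\pi/k_\nu$.

Choose an open ball $U_{\nu,0}\subset B'_\nu$, centred off the rotation axis and so small that the balls
$$U_{\nu,j}:=\rho^j(U_{\nu,0}),\qquad j\in\mathbb Z/k_\nu,$$
have pairwise disjoint closures. Set
$$K:=S\setminus\bigcup_{\nu,j}U_{\nu,j}.$$
Then $K$ is closed and $\rho$-invariant, and the balls $U_{\nu,j}$ are the components of its complement.

Next we colour the balls. Fix functions $\varepsilon_\nu:\mathbb Z/k_\nu\to\{0,1\}$, to be specified in Section 3.3, and call $\varepsilon_\nu(j)$ the *colour* of $U_{\nu,j}$.

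Let $\beta_\nu\in C^\infty(S)$ be positive on $U_{\nu,0}$, zero elsewhere, and have exactly one critical point in $U_{\nu,0}$. For $\delta_\nu>0$ put $w_{\nu,j}:=\delta_\nu\,\beta_\nu\circ\rho^{-j}$. Define
$$u_0:=-\sum_{\varepsilon_\nu(j)=1}w_{\nu,j},\qquad u_1:=\sum_{\varepsilon_\nu(j)=0}w_{\nu,j},\qquad w:=u_1-u_0=\sum_{\nu,j}w_{\nu,j}.$$
We choose the $\delta_\nu$ so that these series converge in $C^\infty$ to small functions. In particular we require $\|w\|_{C^0}<1$. We will use three properties.

- **(F1)** $w\circ\rho=w$.
- **(F2)** Both $u_i$ and $du_i$ vanish on $K$ and on every ball of colour $i$.
- **(F3)** On a ball of colour $1-i$, the function $u_i$ has exactly one critical point.

By (F2), the zero section of $T^*S$ is contained in the union of the graphs of $du_0$ and $du_1$. These graphs will be the two invariant fronts.

## 3 A metric with two invariant fronts

### 3.1 The definition of the metric

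From now on write $f_0,f_1$ for the functions $f_{u_0},f_{u_1}$ of Lemma 2.1. Define functions on $P$ by
$$t:=\tfrac12(f_0+f_1),\qquad D:=f_1-f_0 .$$
Since $|df_0|=|df_1|=1$ with respect to $g_0$, we have
$$\langle dt,dD\rangle=0,\qquad|dt|^2=1-\tfrac14|dD|^2.\tag{3.1}$$

The function $t$ is $C^\infty$-close to $r$, so its gradient lines foliate $P$. For $z\in P$, define $y(z)\in S$ by requiring that the gradient line of $t$ through $z$ starts at $(r_0,y(z))$. Then $(t,y)$ are coordinates, $C^\infty$-close to $(r,\theta)$, which identify
$$Q:=\{a\le t\le b\}\subset(a',b')\times S$$
with $[a,b]\times S$.

By (F2) and Lemma 2.1, on $[r_0,r_1]\times K$ we have $f_0=f_1=t=r$, and all three gradients equal $\partial_r$. Distinct integral curves of a vector field do not meet. We conclude:

**(∗)** *For the metric $g_0$, a gradient line of $f_0$, $f_1$ or $t$ either is radial and lies over $K$, or lies entirely over a single ball $U_{\nu,j}$.*

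In particular $y=\theta$ over $K$, and $y\in U_{\nu,j}$ if and only if $\theta\in U_{\nu,j}$.

By (3.1), $D$ is constant along the gradient lines of $t$. Since $D=w$ on the inner boundary, $D=w(y)$. These lines are orthogonal to the level sets of $t$. Hence on $Q$,
$$g_0=N^{-2}dt^2+h_t,\qquad N^2=1-\tfrac14|dw|^2_{h_t},\tag{3.2}$$
where $h_t$ is a family of metrics on $S$.

We now twist this description by the flow of $Z$. Let $\chi:[a,b]\to[0,1]$ be smooth, equal to $0$ near $a$ and to $1$ near $b$. On $Q$ set
$$V:=\partial_t+\chi'(t)Z(y),\qquad\widehat D(t,y):=w\big(\rho_{-\chi(t)}(y)\big),\qquad\widehat N^2:=1-\tfrac14|d_y\widehat D|^2_{h_t}.$$
Then $dt(V)=1$ and $d\widehat D(V)=0$. Define
$$g:=\widehat N^{-2}dt^2+h_t\big(dy-\chi'Z\,dt,\ dy-\chi'Z\,dt\big),\tag{3.3}$$
$$\widehat f_0:=t-\tfrac12\widehat D,\qquad\widehat f_1:=t+\tfrac12\widehat D .$$
Outside $Q$, put $g:=g_0$ on $M$ and $\widehat f_i:=f_i$ on $P$.

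**Lemma 3.1.** *The tensor $g$ is a smooth metric on $M$. It equals $g_0$ outside $C$, and it tends to $g_0$ in $C^\infty$ as $(Z,u_0,u_1)\to0$. The functions $\widehat f_i$ are smooth on $P$ and satisfy $|d\widehat f_i|_g=1$.*

*Proof.* Near $t=a$ and near $t=b$ we have $\chi'=0$ and $\widehat D=w(y)$. Near $t=b$ this uses (F1). By (3.2), in both places $g=g_0$ and $\widehat f_i=f_i$, so the definitions fit together smoothly. For $y\notin B$ both $Z$ and $w$ vanish nearby, so $g=g_0$ there too. Thus $g=g_0$ outside $C$.

The convergence follows from Lemma 2.1 and (3.3), because (3.3) depends continuously on $(Z,u_0,u_1)$ and gives $g_0$ when all three vanish.

For the metric $g$, the vector $\widehat NV$ has length one and is orthogonal to the level sets of $t$, and these level sets carry the metrics $h_t$. So a covector $\eta$ with $y$-component $\eta_y$ has
$$|\eta|_g^2=\widehat N^2\,\eta(V)^2+|\eta_y|^2_{h_t}.\tag{3.4}$$
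For $\eta=d\widehat f_i$ we have $\eta(V)=1$ and $\eta_y=\mp\frac12d_y\widehat D$. The right-hand side is therefore $1$. ∎

### 3.2 The return maps of the two fronts

For $i\in\{0,1\}$ define a map $F_i:S\to S$ as follows. Start at $(r_0,\theta)$ and follow the $g$-gradient line of $\widehat f_i$ to the outer boundary of $P$. From there follow the $g_0$-gradient line of $f_i$ backwards to the inner boundary. The point reached is $(r_0,F_i(\theta))$. Both gradient fields are close to $\partial_r$, so $F_i$ is a diffeomorphism. It is the identity outside $B$, and hence preserves $B$.

**Lemma 3.2.** *We have $F_i(K)=K$ and $F_i(U_{\nu,j})=U_{\nu,j+1}$.*

*Proof.* By (3.4), on $Q$ we have
$$\nabla^g\widehat f_i=\widehat N^2V\mp\tfrac12\nabla^{h_t}\widehat D .$$
Use coordinates $(t,\zeta)$ with $\zeta:=\rho_{-\chi(t)}(y)$. In these coordinates $V=\partial_t$ and $\widehat D=w(\zeta)$. So the $\zeta$-component of $\nabla^g\widehat f_i$ vanishes wherever $dw(\zeta)=0$, and in particular for $\zeta\in K$. Along a gradient line, $\zeta$ is therefore either a constant in $K$ or stays in one ball $U_{\nu,j}$.

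At $t=a$ we have $y=\zeta$, and at $t=b$ we have $y=\rho(\zeta)$. Thus a line that enters $Q$ over $K$ leaves it over $K$, and a line that enters over $U_{\nu,j}$ leaves over $U_{\nu,j+1}$. By (∗), the remaining steps in the definition of $F_i$ preserve $K$ and each ball. Since $F_i$ is a bijection, the resulting inclusions are equalities. ∎

**Lemma 3.3.** *Let $\theta\in B$ and $i\in\{0,1\}$. Let $\sigma:\mathbb R\to M$ be the $g$-geodesic with $\sigma(0)=(r_0,\theta)$ and $\dot\sigma(0)=\nabla f_i$. For $m\in\mathbb Z$ put*
$$s_m:=2\pi m+u_i(F_i^m\theta)-u_i(\theta).$$
*Then $\sigma(s_m)=(r_0,F_i^m\theta)$ and $\dot\sigma(s_m)=\nabla f_i$. Moreover, $\sigma|_{[s_{m-1},s_m]}$ passes through $x$ if and only if $du_i(F_i^m\theta)=0$. In that case it does so exactly once, at time $s_m-r_0$.*

*Proof.* Since $F_i$ is a bijection of $B$, it suffices to treat $m=1$. Put $\theta':=F_i(\theta)\in B$.

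By Lemma 3.1, $\sigma$ crosses $P$ as a gradient line of $\widehat f_i$. It reaches the outer boundary at a point $z$, with velocity $\nabla f_i(z)$, after time
$$f_i(z)-r_0-u_i(\theta).$$

Let $\sigma_0$ be the $g_0$-geodesic through $z$ with the same velocity. By the definition of $F_i$, it came from $(r_0,\theta')$, where its velocity was $\nabla f_i$, and it took time $f_i(z)-r_0-u_i(\theta')$ to reach $z$. Since $\sigma_0$ is $2\pi$-periodic, it continues from $z$ and is back at $(r_0,\theta')$, with velocity $\nabla f_i$, after a further time
$$2\pi-\big(f_i(z)-r_0-u_i(\theta')\big).$$

For small $u_i$, this last arc is uniformly close to $c_{\theta'}|_{[r_1,2\pi+r_0]}$. By (2.1) and compactness it avoids $C$. So it is also a $g$-geodesic, and $\sigma$ follows it. Adding the two times gives $s_1$.

The part of $\sigma$ in $P$ does not meet $x$. If the remaining arc meets $x$, then $\sigma_0$ is one of the geodesics $c_\eta$ up to a time shift. It therefore crosses $\{r=r_0\}$ radially, and so $du_i(\theta')=0$. Conversely, if $du_i(\theta')=0$ then $\sigma_0$ is a time shift of $c_{\theta'}$. It then meets $x$ once per period, at time $r_0$ before it reaches $(r_0,\theta')$. ∎

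### 3.3 Proof of Theorem 1.3

Since $g=g_0$ near $x$, the sphere $S$ is also the unit sphere for $g$. Let $\gamma_\theta$ be the $g$-geodesic with $\gamma_\theta(0)=x$ and $\dot\gamma_\theta(0)=\theta$.

If $\theta\notin B\cup(-B)$, then $c_\theta$ avoids $C$, so $\gamma_\theta=c_\theta$. If $\theta\in-B$, then $\gamma_\theta(s)=\gamma_{-\theta}(-s)$. It is therefore enough to understand $\gamma_\theta$ for $\theta\in B$, in both time directions.

Given $\theta\in B$, let $i=0$ if $\theta\in K$, and otherwise let $i$ be the colour of the ball containing $\theta$. By (F2), $u_i(\theta)=0$ and $du_i(\theta)=0$. Hence $s\mapsto\gamma_\theta(r_0+s)$ is the geodesic $\sigma$ of Lemma 3.3, and
$$\gamma_\theta^{-1}(x)=\big\{2\pi m+u_i(F_i^m\theta)\ \big|\ m\in\mathbb Z,\ du_i(F_i^m\theta)=0\big\}.\tag{3.5}$$
Combining this with Lemma 3.2 and (F2), we obtain
$$\gamma_\theta(2\pi m)=x\quad\text{if }\theta\in K\cap B,\quad\text{or if }\theta\in U_{\nu,j}\text{ and }\varepsilon_\nu(j+m)=\varepsilon_\nu(j).\tag{3.6}$$

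We now choose the colours. Set
$$\varepsilon_\nu(j):=j\bmod2\qquad\text{for }j=0,1,\dots,k_\nu-1 .$$
Since $k_\nu$ is odd, the colours alternate around the cycle, except that $\varepsilon_\nu(k_\nu-1)=\varepsilon_\nu(0)=0$. This has two consequences.

- **(C1)** From any ball, another ball of the same colour is reached within three steps, both forwards and backwards.
- **(C2)** If $k_\nu\nmid m$, there is $j$ with $\varepsilon_\nu(j+m)\ne\varepsilon_\nu(j)$. Indeed, a shift that preserves the colouring must fix the unique adjacent pair of equal colours.

**Proof of (1).** This follows from (3.6) and (C1).

**Proof of (2).** Suppose that $\gamma_\theta(l)=x$ for all $\theta\in S$, where $l>0$. Taking $\theta\notin B\cup(-B)$ shows that $l=2\pi m$ for some integer $m\ge1$. Choose $\nu$ with $k_\nu>m$, choose $j$ as in (C2), and put $i:=\varepsilon_\nu(j)$.

The map $F_i^m$ sends $U_{\nu,j}$ onto $U_{\nu,j+m}$, which has colour $1-i$. By (F3) there is $\theta\in U_{\nu,j}$ with $du_i(F_i^m\theta)\ne0$. By (3.5), every visit of $\gamma_\theta$ to $x$ then occurs within time $\|w\|_{C^0}<1$ of $2\pi m'$ for some integer $m'\ne m$. So $\gamma_\theta(l)\ne x$, a contradiction.

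**Proof of (3).** Let $l_\mu:=2\pi k_1\cdots k_\mu$. By (3.6), $\gamma_\theta(\pm l_\mu)=x$ for every $\theta\in B$ that does not lie in a ball $U_{\nu,j}$ with $\nu>\mu$.

Suppose $\theta$ does lie in such a ball. Put
$$e_\mu:=\sup_{\nu>\mu,\ j}\|w_{\nu,j}\|_{C^1},$$
so that $e_\mu\to0$. By Lemmas 3.2 and 3.3, at a time within $e_\mu$ of $r_0\pm l_\mu$ the geodesic $\gamma_\theta$ crosses $\{r=r_0\}$ with a velocity within $O(e_\mu)$ of $\partial_r$. Following it backwards for time $r_0$ gives
$$d\big(\gamma_\theta(\pm l_\mu),x\big)=O(e_\mu),$$
uniformly in $\theta$.

**The variant (1′).** Take instead $\varepsilon_\nu(0)=1$, and $\varepsilon_\nu(j)=0$ for $j\ne0$. Property (C2) still holds, so (2) and (3) are proved exactly as before. Applying (3.6) with $m=\pm k_\nu$ shows that $(M,g)$ is a $Z^x$-manifold.

By (F3), all but finitely many $\theta\in U_{\nu,0}$ satisfy $du_1(F_1^m\theta)\ne0$ for every $m$ with $0<m<k_\nu$. By (3.5), their first return time is $2\pi k_\nu$. These times are unbounded.

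Finally, Lemma 3.1 shows that in both cases $g$ is as close to $g_0$ as we please, and agrees with $g_0$ outside the ball of radius $R$ about $x$. ∎

## 4 The Bott–Samelson theorem for bounded return times

We now work in the setting of Theorem 1.4, and fix an auxiliary Riemannian metric on $M$. Let $\pi:T^*M\to M$ be the footpoint map. By Sard's theorem we can fix a regular value $y\ne x$ of the map
$$\Lambda_x\times(0,\infty)\to M,\qquad(z,t)\mapsto\pi(\phi^t(z)).$$
Its preimages are the Reeb chords from $\Lambda_x$ to $\Lambda_y$, and they are all non-degenerate. Let $\mathcal N(T)$ be the number of those with $t\le T$. It is finite, because they form a discrete closed subset of $\Lambda_x\times[0,T]$.

### 4.1 Counting chords

Cutting an orbit at its visits to a given point is familiar from the study of light blocking [LS07, BG08]. Here it gives the following bound.

**Lemma 4.1.** *We have $\mathcal N(T)=O(T)$ as $T\to\infty$.*

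*Proof.* The Reeb field is nowhere tangent to the compact Legendrian $\Lambda_x$. Hence there is $\tau>0$ such that any two visits of an orbit to $\Lambda_x$ are at least time $\tau$ apart.

Given a chord of length at most $T$, consider the part after its last visit to $\Lambda_x$. By hypothesis this part has length at most $L$, so there are at most $\mathcal N(L)$ possibilities for it. It determines the whole orbit. The chord is then determined by which visit to $\Lambda_x$ it starts at, and there are at most $1+T/\tau$ choices. Thus
$$\mathcal N(T)\le\mathcal N(L)\,(1+T/\tau).\qquad∎$$

### 4.2 Chords and the homology of the path space

Let $\Omega$ be the space of paths in $M$ from $x$ to $y$, and let $\Omega^T$ be the subspace of paths of length at most $T$. For a prime $p$, put
$$b_p(T):=\operatorname{rank}\big(\mathrm H_*(\Omega^T;\mathbb F_p)\to\mathrm H_*(\Omega;\mathbb F_p)\big).$$
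We quote three results. The first is the filtered comparison between the chord complex and the path space. It rests on the isomorphism of Abbondandolo and Schwarz [AS06], and for geodesic flows it is simply the Morse inequality.

**Theorem 4.2** ([MS11], [FLS15]). *There is $c>0$ such that, for every prime $p$, we have $\mathcal N(T)\ge b_p(cT)$ for all sufficiently large $T$.*

**Theorem 4.3** ([Gro78]). *For a closed simply connected Riemannian manifold $X$ there is $A>0$ such that, for $k\ge1$, every class of degree $k$ in the homology of the based loop space $\Omega X$ is represented by loops of length at most $Ak$.*

**Theorem 4.4** ([FLS15, Section 2], based on [McC87]). *Let $X$ be a closed simply connected manifold of dimension at least two. Suppose that*
$$\sum_{k\le m}\dim\mathrm H_k(\Omega X;\mathbb F_p)=O(m)$$
*for every prime $p$. Then the ring $\mathrm H^*(X;\mathbb Z)$ is generated by one element.*

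### 4.3 Proof of Theorem 1.4

By Lemma 4.1 and Theorem 4.2,
$$b_p(T)=O(T)\quad\text{for every prime }p.\tag{4.1}$$

Suppose first that $\pi_1(M)$ is infinite. In degree zero, $b_2(T)$ counts the homotopy classes that contain a path of length at most $T$. There are at least $\kappa T$ of these, for some $\kappa>0$ and all large $T$. By (4.1) the group $\pi_1(M)$ has linear growth, so it is virtually $\mathbb Z$ [WvdD84]. Let $M'$ be a finite cover of $M$ with $\pi_1(M')=\mathbb Z$.

If $\widetilde M$ were $\mathbb F_2$-acyclic, then $M'$ would have the mod $2$ homology of a circle. This is impossible for a closed manifold of dimension $n\ge2$. So the top non-zero group $\mathrm H_d(\widetilde M;\mathbb F_2)$ has $d>0$.

It follows that $\mathrm H_*(\Omega\widetilde M;\mathbb F_2)$ is non-zero in infinitely many degrees. Otherwise the top corner of the Serre spectral sequence of the path fibration over $\widetilde M$ would survive.

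Hence for every $J$ there are $J$ linearly independent classes in the homology of the space of contractible loops at $x$, represented by loops of length at most some $\ell_J$. Concatenating them with paths from $x$ to $y$ in distinct homotopy classes gives
$$b_2(T+\ell_J)\ge J\kappa T\quad\text{for all large }T .$$
Since $J$ is arbitrary, this contradicts (4.1). So $\pi_1(M)$ is finite.

Now $\widetilde M$ is closed, and each component of $\Omega$ is homotopy equivalent to $\Omega\widetilde M$. By Theorem 4.3 and (4.1), for every prime $p$,
$$\sum_{k\le m}\dim\mathrm H_k(\Omega\widetilde M;\mathbb F_p)\le b_p\big(Am+d(x,y)\big)=O(m).$$
Theorem 4.4 completes the proof. ∎
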